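# Exponentially many deformation types of complex surfaces on one simply connected symplectic four-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct simply connected symplectic four-manifolds, each of which is the canonical symplectic manifold of exponentially many (in $K^2$) deformation classes of surfaces with ample canonical bundle. We also prove that the $abc$-surfaces of Catanese and Wajnryb are canonically symplectomorphic whenever their Chern numbers agree. This answers a question of Catanese.

## 1. Introduction

Let $X$ be a smooth complex projective surface with $K_X$ ample. By Moser's theorem, a Kähler form in the class $c_1(K_X)$ is unique up to symplectomorphism and is invariant under deformation. This is the *canonical symplectic structure*, which Catanese [C1] defined for all minimal surfaces of general type. The basic question is how much of the deformation type of $X$ it remembers.

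### Previous results

* Catanese [C1] proved that Manetti's diffeomorphic, deformation inequivalent surfaces [M2] are canonically symplectomorphic. They are not simply connected.

* An *$abc$-surface* $S(a,b,c)$ is a smooth cover $z^2=f,\ w^2=g$ of $\mathbb P^1\times\mathbb P^1$, where $f$ and $g$ have bidegrees $(2a,2b)$ and $(2c,2b)$. It is simply connected. Catanese and Wajnryb [CW] proved that for $a,b,c\ge2$ its diffeomorphism type depends only on $b$ and $a+c$, and that arbitrarily many deformation types occur in one diffeomorphism type. Whether these surfaces are canonically symplectomorphic was left open in [CW], [C1] and [CLW, Question 3]. Catanese, Lönne and Wajnryb showed that certain associated braid monodromy factorizations do distinguish them, and suggested that the answer might be negative [CLW].

* Akhmedov, Auroux and Katzarkov [AAK], building on [AK], recently proved that the two deformation types of Horikawa surfaces with $K^2=16m$ are canonically symplectomorphic. This gives *two* deformation types on one simply connected symplectic manifold.

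* For simply connected surfaces, the best lower bound I know for the number of deformation types is Manetti's $(K^2)^{\frac15\log K^2}$, along a sequence of homeomorphism types [M1]. See [LP] for surfaces with infinite fundamental group. For regular surfaces there is the upper bound $(K^2)^{77(K^2)^2}$ [C2].

### New results

**Theorem A.** *There is a constant $\kappa>0$ such that, for every sufficiently large $n$, there are at least $e^{\kappa n}$ simply connected surfaces with ample canonical bundle and $K^2\le n$ which are all canonically symplectomorphic and pairwise not deformation equivalent.*

By the Aubin–Yau theorem, a single symplectic form is therefore Kähler–Einstein for exponentially many deformation inequivalent complex structures. To my knowledge, the exponential bound is new for simply connected surfaces even with "symplectomorphic" weakened to "homeomorphic".

**Theorem B.** *Consider the $abc$-surfaces with $a,c\ge1$, $a+c\ge3$ and $b\ge2$. Two of them are canonically symplectomorphic if and only if they have the same $K^2$ and $\chi(\mathcal O)$. In particular, the canonical symplectic type depends only on $b$ and $a+c$.*

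Both theorems rest on an exchange theorem for iterated double covers (Theorem 2.1). It says that a rational curve can be moved from the first defining line bundle to the second without changing the canonical symplectic manifold. We prove it in Sections 3–5. In Sections 6–7 we make $4d^2$ independent exchanges on surfaces with $K^2=O(d^2)$, and show that the deformation type remembers almost all of them.

Apart from standard theorems, the proofs use one result from [CW]: a relation in the mapping class group, stated as Theorem 4.1.

## 2. Towers and the exchange theorem

We write line bundles additively and usually omit pullbacks. Let $A_1,\dots,A_k$, with $k\ge2$, be line bundles on a projective manifold $Y$, and let $z_j$ be the fibre coordinate of $A_j$. For $I\subset\{1,\dots,k\}$ put $A_I=\sum_{i\in I}A_i$ and $z_I=\prod_{i\in I}z_i$. A *system of type $A$* is a set of equations

$$
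z_1^2=f_1+g_1z_2,\qquad z_2^2=f_2+g_2z_1,\qquad z_j^2=\sum_{I\subset\{1,\dots,j-1\}}f_{j,I}\,z_I\quad(3\le j\le k).\tag{1}
$$

The coefficient of $z_I$ in the $j$-th equation is a section of $2A_j-A_I$ on $Y$. The systems of type $A$ form a vector space. Each defines a finite flat cover of $Y$ of degree $2^k$, whose structure sheaf is $\bigoplus_I\mathcal O_Y(-A_I)$. By adjunction, its canonical bundle is the pullback of $K_Y+\sum A_j$.

If $g_1=0$, we call the cover a *tower of type $A$*. It is a sequence of double covers
$$Y_k\to Y_{k-1}\to\dots\to Y_0=Y,$$
where $Y_j$ is obtained by taking the square root of an arbitrary section of $2A_j$ on $Y_{j-1}$. These are Manetti's simple iterated double covers [M1]. If $Y_k$ is smooth, so is each $Y_j$, by flatness.

The smooth towers of type $A$ are parametrized by a Zariski open subset of a vector space. So if $K_Y+\sum A_j$ is ample, they are all canonically symplectomorphic.

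**Theorem 2.1 (Exchange).** *Let $Y$ be a smooth projective surface and $E\subset Y$ a smooth rational curve with $E^2\le0$. Put*
$$\alpha=(1,2,4,\dots,2^{k-1}),\qquad \alpha'=(2,1,4,\dots,2^{k-1}).$$
*Let $B_1,\dots,B_k$ be line bundles, and put $A_j=B_j+\alpha_jE$ and $A'_j=B_j+\alpha'_jE$. Assume that:*

1. *the numbers $m_j=B_j\cdot E$ satisfy $m_1=m_2\ge2$, and $m_j\ge m_1+\dots+m_{j-1}$ for $j\ge3$;*
2. *all $B_j$, $A_j$, $A'_j$ are globally generated;*
3. *$K_Y+\sum A_j$ and $K_Y+\sum B_j+2E$ are ample.*

*Then the smooth towers of types $A$ and $A'$ are canonically symplectomorphic.*

## 3. Comparing two degenerations

A *simple degeneration* is a proper holomorphic map $t:\mathcal X\to\Delta$ from a smooth threefold to a disc, whose central fibre is a reduced divisor $Z=Z_1\cup Z_2$. Here $Z_1,Z_2$ are smooth projective surfaces meeting transversally along a smooth connected curve $F$.

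We shrink $\Delta$ freely. Thus the other fibres $X_t$ are smooth and $\mathcal X$ deformation retracts onto $Z$. If $N_i$ is the normal bundle of $F$ in $Z_i$, the Hessian of $t$ identifies $N_2$ with $N_1^{-1}$.

The next proposition is a form of the deformation invariance of the symplectic sum [G]. We prove it directly because we need exact control of the cohomology class.

**Proposition 3.1.** *Let $\mathcal X,\mathcal X'$ be simple degenerations with central fibres $Z_1\cup_FZ_2$ and $Z_1\cup_FZ_2'$, having the same pair $(Z_1,F)$, with $K_{Z_1}+2F$ ample. Suppose that $(Z_2,F)$ is joined to $(Z_2',F)$ by a smooth family $(S_s,F_s)$, $s\in[0,1]$, of complex surfaces with smooth complex curves, such that:*

* *each $K_{S_s}$ is ample;*
* *there is a smooth family of isomorphisms $\nu_s:N_1^{-1}\to N_{F_s/S_s}$ of $C^\infty$ complex line bundles, covering diffeomorphisms $F\to F_s$, with $\nu_0$ and $\nu_1$ equal to the identity.*

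*Then for small $t\ne0$ the surfaces $X_t$ and $X'_t$ have ample canonical bundles and are canonically symplectomorphic.*

*Proof.* The line bundle $K_{\mathcal X}+Z_2$ restricts to $K_{Z_1}+2F$ on $Z_1$, to $K_{Z_2}$ on $Z_2$, and to $K_{X_t}$ on $X_t$. It is therefore relatively ample, and its Chern class contains a Kähler form $\Omega$. Define $\Omega'$ on $\mathcal X'$ in the same way.

*Step 1: identifying the total spaces.* By Ehresmann's theorem for pairs, there are diffeomorphisms $\varphi_s:(Z_2,F)\to(S_s,F_s)$ inducing $\nu_s$, with $\varphi_0=\mathrm{id}$. Choose Kähler forms in $c_1(K_{S_s})$, smoothly in $s$, that equal the restrictions of $\Omega$ and $\Omega'$ at the two ends. Their pullbacks form a path of cohomologous symplectic forms on $Z_2$, all positive on $F$. On $Z_1$, the linear path from $\Omega$ to $\Omega'$ has the same properties.

The canonical sections $u,v$ of $\mathcal O(Z_2)$ and $\mathcal O(Z_1)\cong\mathcal O(Z_2)^{-1}$ have product $t$. Near $F$, identify $\mathcal O(Z_2)$ smoothly with the pullback of $N_1$ under a retraction onto $F$, and use the dual identification for $\mathcal O(Z_1)$. This identifies a neighbourhood of $F$ with a neighbourhood of the zero section of $N_1\oplus N_2$, in such a way that $t=uv$. Do the same for $\mathcal X'$.

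By uniqueness of tubular neighbourhoods, $\mathrm{id}_{Z_1}$ and $\varphi_1$ are isotopic, fixing $F$ pointwise, to maps that are the identity near $F$ in these coordinates. The resulting map of central fibres extends to a diffeomorphism $\mathcal X\to\mathcal X'$ over $\Delta$. Near $F$ we use the identity. Elsewhere we use parallel transport along the rays of $\Delta$, for connections on $\mathcal X\setminus F$ and $\mathcal X'\setminus F$ that agree near $F$.

We now regard $\Omega$ and $\Omega'$ as forms on the same manifold $\mathcal X$. On each $Z_i$ they are joined by a smooth path $\omega_{i,s}$ of cohomologous symplectic forms that are positive on $F$.

*Step 2: $\Omega$ and $\Omega'$ are cohomologous on $\mathcal X$.* The identification preserves the class of $Z_2$, so it suffices to compare $K_{\mathcal X}|_Z$ with $K_{\mathcal X'}|_Z$. The first is obtained by gluing $K_{Z_1}+F$ to $K_{Z_2}+F$ through their residue isomorphisms with $K_F$, taken with opposite signs.

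The bundle $\varphi_s^*(K_{S_s}+F_s)$ restricts on $F$, by residue, to the canonical bundle of a complex structure $j_s$. All the $j_s$ induce the same orientation, and $j_1=j_0$. Taking $(1,0)$-parts with respect to $j_0$ identifies this restriction with $K_F$, by the identity when $s=0,1$. Gluing to $K_{Z_1}+F$ gives a continuous family of line bundles on $Z$ from $K_{\mathcal X}|_Z$ to $K_{\mathcal X'}|_Z$. Hence $\Omega'=\Omega+d\eta$ for a one-form $\eta$ on $\mathcal X$.

*Step 3: matching the paths along $F$.* Write $\omega_{i,s}=\Omega|_{Z_i}+d\eta_{i,s}$, smoothly in $s$, with $\eta_{i,0}=0$ and $\eta_{i,1}=\eta|_{Z_i}$. Fix $i$ and $s$, and put
$$\beta=(\eta_{i,s}-s\eta)|_F,\qquad \sigma_r=\omega_{i,s}|_F-r\,d\beta\quad(0\le r\le1).$$
Each $\sigma_r$ is an area form, since $\sigma_0$ and $\sigma_1=((1-s)\Omega+s\Omega')|_F$ are positive.

Define vector fields $W_r$ on $F$ by $\iota_{W_r}\sigma_r=\beta$, and extend them to $Z_i$ by a fixed linear extension operator. Let $h_r$ be the inverse of their flow. Moser's computation gives $(h_r^*\omega_{i,s})|_F=\sigma_r$. Moreover
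$$h_1^*\omega_{i,s}=\Omega|_{Z_i}+d\tilde\eta_{i,s},\qquad \tilde\eta_{i,s}=\eta_{i,s}-\int_0^1\iota_{W_r}h_r^*\omega_{i,s}\,dr .$$
Thus $\xi_{i,s}=\tilde\eta_{i,s}-s\eta|_{Z_i}$ pulls back to zero on $F$. It vanishes identically for $s=0,1$, because then $\beta=0$.

The forms $\xi_{1,s},\xi_{2,s}$ extend to a single one-form $\xi_s$ on $\mathcal X$. Near $F$, add their pullbacks under the two projections of $N_1\oplus N_2$; then use a partition of unity. The forms $\Omega_s=\Omega+d(s\eta+\xi_s)$ join $\Omega$ to $\Omega'$. They are symplectic on each $Z_i$, with the complex orientation, and positive on $F$.

*Step 4: the neck.* Identify $N_1\oplus N_2$ with the $\Omega_s$-orthogonal complement of $TF$. There $\Omega_s$ has the form $a_{1,s}+a_{2,s}+b_s$, where $a_{i,s}$ is a positive area form on $N_i$ and $b_s$ pairs $N_1$ with $N_2$. Consider the condition
$$a_{1,s}+a_{2,s}+b_s\ \text{ is positive on every complex line in }N_1\oplus N_2.\tag{2}$$
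It holds for $s$ near $0$ and $1$, because $\Omega$ and $\Omega'$ are Kähler. It is convex in $b_s$, and it holds when $b_s$ is replaced by $0$.

Let $\theta_s=b_s(u,\nabla v)$, cut off away from $F$, where $\nabla$ is a connection on $N_2$. This one-form pulls back to zero on both $Z_i$, and $d\theta_s=b_s$ along $F$. Replace $\Omega_s$ by $\Omega_s-\rho(s)\,d\theta_s$, where $0\le\rho\le1$ vanishes at $0$ and $1$ and equals $1$ outside small neighbourhoods of these points. Then (2) holds for all $s$.

Since $t=uv$, every limit of tangent spaces to $X_t$ as $t\to0$ is either a tangent space to some $Z_i$ or of the form $T_xF\oplus\ell$, with $\ell\subset N_1\oplus N_2$ a complex line. Each $\Omega_s$ is nondegenerate on all these spaces. By compactness, for small $t\neq0$ the forms $\Omega_s|_{X_t}$ are all symplectic. They are cohomologous, so Moser's theorem finishes the proof. ∎

## 4. Undoing the interchange of $z_1$ and $z_2$

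Fix integers $m_j$ as in Theorem 2.1(1), and put $m=m_1=m_2$. Let $\mathcal W_k$ be the space of systems (1) over $\mathbb P^1$ with $A_j=\mathcal O(m_j)$. Let $\mathcal W_k^\circ$ be the Zariski open set of systems $u$ whose curve $F_u$ is smooth. These curves are connected. Let $\Lambda$ denote the pullback of $\mathcal O(1)$.

Interchanging $z_1$ and $z_2$ defines an involution $\tau$ of $\mathcal W_k$ and isomorphisms $\tau_u:F_u\to F_{\tau u}$ over $\mathbb P^1$. A path $\gamma$ in $\mathcal W_k^\circ$ from $u$ to $\tau u$ gives a surface bundle $T_\gamma\to S^1$, by gluing the end fibres with $\tau_u$. We call $\gamma$ *untwisted* if this bundle is trivial, that is, if parallel transport along $\gamma$ is isotopic to $\tau_u$.

Suppose $\gamma$ is untwisted, and choose a trivialization $T_\gamma\cong F_u\times S^1$ that is the identity on the initial fibre. Then
$$\Lambda\ \text{ is isomorphic, as a }C^\infty\text{ line bundle on }T_\gamma,\text{ to the pullback of }\Lambda|_{F_u}.\tag{3}$$
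Indeed, by adjunction the vertical cotangent bundle is $r\Lambda$, where $r=\sum m_j-2>0$. So $r\,c_1(\Lambda)$ is pulled back from $F_u$. Since $H^1(F_u;\mathbb Z)$ is torsion-free, the Künneth formula gives (3).

Consider the subfamily of $\mathcal W_2$ given by $z_1^2=f_1(y)$, $z_2^2=f_2(y)$. When two roots of $f_1$, or two roots of $f_2$, come together and all other roots remain distinct, the curve acquires two nodes. We call each of the two collapsing circles a *vanishing cycle*.

**Theorem 4.1** (Catanese–Wajnryb; statement (∗∗) in [CW, §1], proved in [CW, §§4–5]). *Let $m\ge2$, and let $p(y)$ be a polynomial of degree $2m$ with distinct positive real roots. On the curve $z_1^2=p(y)$, $z_2^2=p(-y)$, the automorphism $\psi(y,z_1,z_2)=(-y,z_2,z_1)$ lies in the subgroup of the mapping class group generated by the Dehn twists about vanishing cycles.*

We also need the following fact about surface braid groups, which goes back to Dolgachev and Libgober [DL].

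**Lemma 4.2.** *Let $M$ be a line bundle of degree $N\ge2g+3$ on a curve $F$ of genus $g$. Every braid in the kernel of $\pi_1(\mathrm{Conf}_NF)\to H_1(F;\mathbb Z)$, based at a reduced divisor in $|M|$, is represented by a loop of reduced divisors in $|M|$.*

*Proof.* The map $\mathrm{Sym}^NF\to\mathrm{Pic}^NF$ is a projective bundle, and $\mathrm{Conf}_NF$ is the complement of the discriminant $\mathfrak D$. So $\mathrm{Conf}_NF\to\mathrm{Pic}^NF$ is smooth and surjective with connected fibres. By [N, Lemma 1.5], the kernel is the image of the fundamental group of a general fibre.

Every divisor of degree at most $4$ imposes independent conditions on $|M|$. Hence a general line $\ell\subset|M|$ meets $\mathfrak D$ only at smooth points, and transversally. Move $\ell$ to a line $\ell'$ in a nearby general fibre. Then $\ell\setminus\mathfrak D$ and $\ell'\setminus\mathfrak D$ are isotopic in $\mathrm{Conf}_NF$. By Zariski's theorem, $\pi_1(\ell'\setminus\mathfrak D)$ surjects onto the fundamental group of the complement of $\mathfrak D$ in that fibre. ∎

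**Proposition 4.3.** *Every $u\in\mathcal W_k^\circ$ is joined to $\tau u$ by an untwisted path.*

*Proof.* It suffices to treat one $u$. Indeed, if $\gamma$ is untwisted and $\delta$ joins $u'$ to $u$, then $\delta\cdot\gamma\cdot(\tau\delta)^{-1}$ is untwisted. We use induction on $k$.

*The case $k=2$.* Consider a system with $g_1=g_2=0$ in which $f_1$ has a double root $y_0$ and all other roots are distinct. Its two nodes are $(y_0,0,\pm c)$, where $c^2=f_2(y_0)\ne0$. Near each node, eliminate $z_2$ by the second equation. The node is then smoothed by a holomorphic function $\lambda_\pm$ on a neighbourhood in $\mathcal W_2$, namely the critical value of the first equation. Up to sign,
$$d\lambda_\pm=\delta f_1(y_0)\pm c\,\delta g_1(y_0).$$
These differentials are independent. So the discriminant is locally the normal crossing divisor $\lambda_+\lambda_-=0$, and its two meridians induce the two Dehn twists separately. The same holds for double roots of $f_2$.

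Let $u$ be the system of Theorem 4.1. It follows that $\psi^{-1}$ is the monodromy of a loop in $\mathcal W_2^\circ$ based at $u$. The path
$$z_1^2=p(e^{-i\theta}y),\qquad z_2^2=p(-e^{-i\theta}y),\qquad0\le\theta\le\pi,$$
joins $u$ to $\tau u$. Its parallel transport is $(y,z_1,z_2)\mapsto(-y,z_1,z_2)$, which equals $\tau_u\circ\psi$. The loop followed by this path is untwisted.

*The case $k\ge3$.* Write a point of $\mathcal W_k^\circ$ as $(u,f)$. Here $u\in\mathcal W_{k-1}^\circ$, and $f$ is any section of $M=2m_k\Lambda$ on $F=F_u$ with simple zeros. We have $N=\deg M=2^km_k$ and
$$2g(F)-2=2^{k-1}(m_1+\dots+m_{k-1}-2)\le N-2^k,$$
so Lemma 4.2 applies.

Take an untwisted path $\gamma$ from $u$ to $\tau u$. The set $\mathcal W_k^\circ$ is the complement of a proper algebraic subset in the product of $\mathcal W_{k-1}^\circ$ with a vector space. So, after a small homotopy, $\gamma$ lifts to a path in $\mathcal W_k^\circ$ from $(u,f)$ to $\tau(u,f)$.

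The last equation gives a section of $2m_k\Lambda$ on $T_\gamma\cong F\times S^1$, whose zero set is a closed braid. By (3), this braid is homologous to $N[\mathrm{pt}\times S^1]$. Its image in $H_1(F;\mathbb Z)$ is therefore zero. By Lemma 4.2, we can precede the lifted path by a loop that moves only $f$, so that the braid becomes trivial.

Now parallel transport of the pair $(F,\operatorname{div}f)$ is isotopic to $\tau_u$. Lift this isotopy to the double cover $F_{(u,f)}$. Parallel transport there is isotopic either to $\tau_{(u,f)}$ or to its composite with $z_k\mapsto-z_k$. In the second case, insert the loop $(u,e^{i\theta}f)$, $0\le\theta\le2\pi$, whose monodromy is $z_k\mapsto-z_k$. ∎

## 5. Proofs of the exchange theorem and Theorem B

The smooth prototype of the next argument is Auroux's lemma that a fibre sum is unchanged when it is twisted by a monodromy element of one summand; see [CW, §3].

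*Proof of Theorem 2.1.* Let $\mathcal Y$ be the blow-up of $Y\times\mathbb C$ along $E\times0$. Its central fibre is $Y\cup_EP$, where the exceptional divisor $P$ is ruled over $E$, with fibre $\mathfrak f$. Let $\mathcal E$ be the strict transform of $E\times\mathbb C$. It is disjoint from the component $Y$. It meets $P$ in a section $E_0$ whose self-intersection in $P$ equals that of $E$ in $Y$.

Put $\mathcal A_j=B_j+\alpha_j\mathcal E$. This line bundle restricts to $A_j$ on the general fibre, to $B_j$ on $Y$, and to $m_j\mathfrak f+\alpha_jE_0$ on $P$. It is generated off $\mathcal E$ by sections coming from $B_j$. It is also isomorphic to $A_j+\alpha_jY$, and so it is generated off $Y$ by sections coming from $A_j$. Hence it is globally generated. Also, every section of $2B_j$ on $Y$ extends to a section of $2\mathcal A_j$. The same statements hold for $\mathcal A'_j=B_j+\alpha'_j\mathcal E$.

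We can thus choose general sections $f_j$ of $2\mathcal A_j$ and $f'_j$ of $2\mathcal A'_j$ with the same restrictions to $Y$. By Bertini's theorem, the equations $z_j^2=f_j$ and the equations $z_j^2=f'_j$ define simple degenerations $\mathcal X$ and $\mathcal X'$ over a small disc. Their general fibres are smooth towers of types $A$ and $A'$. They have the same component $Z_1$ over $Y$ and the same curve $F=F_u$ over $E$. By hypothesis (3) of the theorem, $K_{Z_1}+2F$ is ample. Let $Z_2,Z_2'$ be the components over $P$.

Let $\mathcal V$ be the space of systems (1) over $P$ of type $(\mathcal A_j|_P)$. The surface $Z_2$ is given by some $v_0\in\mathcal V$. Since $m_1=m_2$, the surface $Z_2'$ is given by some $v_1\in\mathcal V$ once we interchange the names of $z_1$ and $z_2$. Restriction to $E$ is a linear map
$$\mathcal V\to\mathcal W_k,\qquad v_0\mapsto u,\quad v_1\mapsto\tau u.$$
This map is surjective. Indeed, by the choice of $\alpha$, each coefficient in (1) is a section of a bundle $\mu\mathfrak f+\nu E_0$ with $\nu\ge0$. Any section of $\mathcal O_E(\mu)$ extends to such a bundle, because $E_0\cap E=\emptyset$.

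Lift an untwisted path from $u$ to $\tau u$ to a path from $v_0$ to $v_1$. Perturb it, fixing the ends, so that it avoids the proper algebraic subset of singular surfaces. Its image remains untwisted. We obtain a family $(S_s,F_s)$ joining $(Z_2,F)$ to $(Z_2',F)$, in which the last curve $F_{\tau u}$ is identified with $F$ by $\tau_u^{-1}$.

The canonical bundle of $S_s$ is the pullback of $K_P+\sum\mathcal A_j|_P$. This has degree $2^k-3>0$ on $\mathfrak f$ and degree $(K_Y+\sum A_j)\cdot E>0$ on $E_0$. Since $E_0^2\le0$, it is ample.

The normal bundle of $F_s$ is the pullback of $N_{E/P}$, which is a multiple of $\Lambda$. At both ends its identification with $N_1^{-1}$ is pulled back from $\mathcal Y$. So the trivialization of $T_\gamma$ and statement (3) of Section 4 give the isomorphisms $\nu_s$. Proposition 3.1 now applies. ∎

*Proof of Theorem B.* Take $Y=\mathbb P^1\times\mathbb P^1$, $k=2$, and $E$ of bidegree $(1,0)$. Put $B_1=\mathcal O(a-1,b)$ and $B_2=\mathcal O(c-2,b)$. The hypotheses of Theorem 2.1 hold when $a\ge1$, $c\ge2$, $b\ge2$ and $a+c\ge4$. So $S(a,b,c)$ and $S(a+1,b,c-1)$ are canonically symplectomorphic. When $a+c=3$ the two families coincide. Hence the symplectic type depends only on $b$ and $a+c$.

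The invariants satisfy
$$K^2=8(a+c-2)(2b-2),\qquad\chi(\mathcal O)-K^2/8=b(a+c).$$
They therefore determine the unordered pair $\{a+c,2b\}$. The only remaining coincidence is $a+c=2b'$, $a'+c'=2b$. In that case the two surfaces are symplectomorphic to $S(b',b,b')$ and $S(b,b',b)$, and these two families are identified by swapping the factors of $Y$. The converse holds because Chern numbers are symplectic invariants. ∎

## 6. Towers that fill a connected component

Let $\mathfrak M$ be Gieseker's moduli space of canonical models of surfaces of general type. Deformation equivalent minimal surfaces give points in the same connected component of $\mathfrak M$.

**Proposition 6.1.** *Let $Y$ be a minimal surface of general type with $q=0$ and $p_g>0$, and let $A_1,\dots,A_k$ be ample. Assume that:*

* *(a) $H^0(Y,2A_i-A_j-A_I)=0$ for all $i<j$ and all $I$;*
* *(b) $H^1(Y,T_Y(-A_I))=0$ for all $I\ne\emptyset$;*
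* *(c) every first-order deformation of $Y$ to which all the $A_j$ extend is trivial.*

*Then the towers of type $A$ with at most rational double points, if any exist, form a connected component of $\mathfrak M$.*

*Proof.* These towers form an irreducible constructible subset of $\mathfrak M$. We show that it is open and closed.

In such a tower each $Y_j$ is normal with rational singularities, being an iterated finite quotient of $Y_k$. It is also a local complete intersection. So for $j\ge1$ it is a canonical model.

*Openness.* We follow the method of [M1]. Let $\rho:Y_i\to Y_{i-1}$ be the double cover and $R=\{z_i=0\}$. There is an exact sequence
$$\rho^*\Omega_{Y_{i-1}}\to\Omega_{Y_i}\to\mathcal O_R(-A_i)\to0,$$
in which the kernel of the first map has finite support. For a line bundle $M$ on $Y$, it gives an exact sequence
$$H^0(R,2A_i+M)\to\operatorname{Ext}^1(\Omega_{Y_i},M)\to\operatorname{Ext}^1(\Omega_{Y_{i-1}},M)\oplus\operatorname{Ext}^1(\Omega_{Y_{i-1}},M-A_i).\tag{4}$$

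Suppose $M=-A_j-A_I$, with $j>i$ and $I\subset\{i+1,\dots,j-1\}$. Identify $R$ with the branch divisor in $Y_{i-1}$. The first term of (4) then lies between $H^0(Y_{i-1},2A_i+M)$ and $H^1(Y_{i-1},M)$ in an exact sequence. After pushing forward to $Y$, these groups vanish by (a) and by Kodaira vanishing. Induction on $i$, starting from (b), shows that $\operatorname{Ext}^1(\Omega_{Y_i},M)=0$ for all such $M$. In particular
$$\operatorname{Ext}^1(\Omega_{Y_{j-1}},-A_j)=0.$$

Now take $i=j$ and $M=\mathcal O$ in (4). The covering involution acts trivially on the first term, and the anti-invariant part of the last term has just been shown to vanish. So the involution acts trivially on $\operatorname{Ext}^1(\Omega_{Y_j},\mathcal O)$. Having finite order, it acts trivially on the Kuranishi space. It therefore extends fibrewise to every small deformation of $Y_j$. The quotient is a deformation of $Y_{j-1}$, and the anti-invariant functions form a line bundle on it extending $-A_j$.

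Thus a small deformation of $Y_k$ is a sequence of flat double covers of a deformation of $Y$. Taking norms shows that each $2^{j-1}A_j$ extends to this deformation of $Y$. The subspace of the Kuranishi space of $Y$ over which these bundles extend has zero tangent space, by (c). So the deformation of $Y$ is trivial.

Finally, $H^1(Y_j,\mathcal O)=\bigoplus_{I\subset\{1,\dots,j\}} H^1(Y,-A_I)=0$, so extensions of line bundles are unique. Going back up the tower, the deformed line bundles are therefore the pullbacks of the $A_j$. Hence all nearby surfaces are towers of type $A$.

*Closedness.* Let $X_0$ represent a point of the closure. There is a flat projective family $\mathcal X\to\Delta$ of canonical models over a smooth pointed curve, with central fibre $X_0$, which over $\Delta\setminus0$ is a family of towers $\pi_t:X_t\to Y$ of type $A$. We shrink $\Delta$ freely. Since $\mathcal X$ is normal, the rational map $\mathcal X\dashrightarrow Y$ is defined at the generic point of $X_0$. This gives $\pi_0:X_0\dashrightarrow Y$.

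We first show that $\pi_0$ has degree $2^k$, by a volume argument in the manner of Kobayashi and Ochiai [KO]. After a finite base change the family has a simultaneous resolution near $0$. So the spaces $H^0(K_{X_t})$ form a vector bundle on which the $L^2$ norm is continuous.

Choose $0\ne\sigma\in H^0(K_Y)$. For $t\neq0$ we have $\|\pi_t^*\sigma\|^2=2^k\|\sigma\|^2$. The section $t\mapsto\pi_t^*\sigma$ is bounded, so it extends over $0$, with the same norm. Near a general point of $X_0$, its value at $0$ is $\pi_0^*\sigma$. Hence $\|\pi_0^*\sigma\|^2=2^k\|\sigma\|^2$, and $\pi_0$ is dominant of degree $2^k$.

Let $\mathcal Y_j$ be the normalization of $Y\times\Delta$ in the function field of the $j$-th level of the family. The valuation defined by $X_0$ lies over $Y\times0$, and its residue degree $2^k$ is the full degree of the field extension. So it is the only valuation over $Y\times0$, and it is unramified. Consequently the central fibre of each $\mathcal Y_j$ is a principal prime divisor, and $\mathcal X$ and $\mathcal Y_k$ are isomorphic in codimension one.

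The bundle $K_{\mathcal X/\Delta}$ and the pullback of $K_Y+\sum A_j$ to $\mathcal Y_k$ agree off the central fibre, so they correspond under this birational map. Both are relatively ample. Hence $\mathcal X\cong\mathcal Y_k$.

The anti-invariant functions of $\mathcal Y_j\to\mathcal Y_{j-1}$ form a reflexive sheaf of rank one. It is isomorphic to $-A_j$ off the central fibre. Since that fibre is principal and prime, it is isomorphic to $-A_j$ everywhere. So $\mathcal Y_j$ is defined by the square root of a section of $2A_j$ on $\mathcal Y_{j-1}$. Restricting to $t=0$ shows that $X_0$ is a tower of type $A$. ∎

## 7. Proof of Theorem A

### The base surface

Fix $d\ge3$. Let $C$ be the curve $w^2=x^{2d}-1$, of genus $d-1$, with hyperelliptic involution $\iota$. Let $S=C\times C$, and let $Y$ be the minimal resolution of $S/(\iota,\iota)$.

The quotient is the double cover of $\mathbb P^1\times\mathbb P^1$ branched along $(x^{2d}-1)(y^{2d}-1)=0$. It has $4d^2$ nodes, indexed by the grid $\mathcal G=\mu_{2d}\times\mu_{2d}$. Let $E_p$, $p\in\mathcal G$, be the corresponding disjoint $(-2)$-curves. For $J\subset\mathcal G$ put $E_J=\sum_{p\in J}E_p$.

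Let $H$ be the pullback of $\mathcal O(1,1)$. Then $H^2=4$ and $K_Y=(d-2)H$, and $H^0(K_Y)$ is the space of polynomials of bidegree $(d-2,d-2)$. So $Y$ is minimal of general type, with $p_g>0$.

A double cover of a simply connected surface, branched along a smooth ample curve, is simply connected. Indeed, the complement of the curve has abelian fundamental group [N, Proposition 3.27], which is therefore generated by a meridian. The resolution of nodes is diffeomorphic to their smoothing, so $Y$ is simply connected. So is every smooth tower over $Y$ with all $A_j$ ample.

We define eleven classes $D_4,\dots,D_{14}$ on $Y$. It is essential that their number does not depend on $d$.

* Partition $\mu_{2d}$ into three sets of size at most $d-1$. This partitions $\mathcal G$ into nine product blocks. Let $D_4,\dots,D_{12}$ be the divisors $E_J$ of these blocks.

* Let $h$ be either the identity of $C$ or the rotation $(x,w)\mapsto(e^{\pi i/d}x,w)$. Its graph $\Gamma_h\subset S$ is invariant under $(\iota,\iota)$, and $2\Gamma_h$ descends to a Cartier divisor on the quotient. Let $D_{13},D_{14}$ be the pullbacks of these two divisors to $Y$.

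**Lemma 7.1.** *A first-order deformation $Y_\varepsilon$ of $Y$ to which the line bundles $D_4,\dots,D_{14}$ extend is trivial.*

*Proof.* Let $J$ be a block. By interpolation, its points impose independent conditions on polynomials of bidegree $(d-2,d-2)$. Since $H^1(K_Y)=0$, this gives $H^1(K_Y-E_J)=0$, and so $H^1(\mathcal O(E_J))=0$. The section defining $E_J$ therefore extends to $Y_\varepsilon$. Hence all the curves $E_p$ extend.

Let $\tilde S$ be the blow-up of $S$ at the fixed points of $(\iota,\iota)$. It is a double cover of $Y$ branched along $E_{\mathcal G}$. The obstruction to extending a line bundle is additive, and extensions are unique because $q(Y)=0$. So the square root of $E_{\mathcal G}$ extends, and with it the double cover. We obtain an invariant class $\tilde\theta\in H^1(T_{\tilde S})$.

The kernel of the blow-down map $H^1(T_{\tilde S})\to H^1(T_S)$ is $\bigoplus_pT_pS$, on which the involution acts by $-1$. So $\tilde\theta$ is determined by its image
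$$(\theta_1,\theta_2)\in H^1(T_C)^\iota\oplus H^1(T_C)^\iota.$$

The bundles $\mathcal O(2\Gamma_h)$ extend to this deformation of $S$. So the correspondence $h^*$ on $H^1(C)$ preserves the Hodge filtration to first order. This means that $\theta_1$ and $h^*\theta_2$ induce the same map $H^0(K_C)\to H^1(\mathcal O_C)$. Products of holomorphic one-forms span the $\iota$-invariant quadratic differentials, so $\theta_1=h^*\theta_2$.

Using both choices of $h$, we find that $\theta_1=\theta_2$ is invariant under $\iota$ and the rotation. The quotient of $C$ by these is $x^{2d}:C\to\mathbb P^1$, which has three branch points. So there are no nonzero invariant quadratic differentials, and $\theta_1=\theta_2=0$.

Thus the deformation of $\tilde S$ is trivial. Its involution is constant, since $H^0(T_{\tilde S})=0$. So the quotient $Y_\varepsilon$ is trivial. ∎

Put $L=3dH-E_{\mathcal G}$.

**Lemma 7.2.**

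1. *$L$ is ample and $L-K_Y$ is nef.*
2. *$2L\pm D$ is nef if $D=E_J$ for any $J\subset\mathcal G$, or if $D=D_{13}$ or $D_{14}$.*
3. *If $A-32L$ is nef, then $A$ is ample and globally generated, and $H^1(T_Y(-A))=0$.*

*Proof.* (1) The ideal of the grid is generated by sections of $\mathcal O(2d,2d)$, and $Y$ is a double cover of the blow-up of the grid. So $2dH-E_{\mathcal G}$ is nef. Intersecting separately with the $E_p$ and with all other curves shows that every $2dH-E_J$ is nef. The class $L=dH+(2dH-E_{\mathcal G})$ has positive square and is positive on every curve, so it is ample. Also $L-K_Y=2H+(2dH-E_{\mathcal G})$ is nef.

(2) The classes
$$L+E_J=dH+(2dH-E_{\mathcal G\setminus J}),\qquad 2L-E_J=2(2dH-E_{\mathcal G})+(2dH-E_J)$$
are nef. On $S$ we have $\Gamma_h+\Gamma_{\iota h}\sim H$. Each of these two graphs has $H$-degree $4$ and square $4-2d$. Hence $dH+2\Gamma_h$ and $dH-2\Gamma_h\sim(d-2)H+2\Gamma_{\iota h}$ are nef. Since $L-dH$ is nef, (2) follows.

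(3) By Reider's theorem [R], $K_Y+3L+N$ is globally generated for every nef $N$. This applies to $A$. By the same theorem, $Q=K_Y+4L$ is very ample. So $V=\Omega_Y(2Q)$ is globally generated, and $\det V=K_Y+4Q$. The class
$$N=A-K_Y-6Q=(A-31L)+7(L-K_Y)$$
is ample. Griffiths' vanishing theorem [La, §7.3] gives $H^1(K_Y\otimes V\otimes\det V\otimes N)=0$. This group is $H^1(\Omega_Y(K_Y+A))$, which is dual to $H^1(T_Y(-A))$. ∎

### The surfaces

Take $k=14$ and $D_3=0$. For each of the $2^{4d^2}$ subsets $J\subset\mathcal G$, define a type $A^J$ by
$$A^J_1=100L+E_J,\qquad A_2^J=100L+1000dH+E_{\mathcal G\setminus J},\qquad A_j^J=10^{j+1}L+D_j\quad(3\le j\le14).$$
By Lemma 7.2(2), each $A_j^J-32L$ is nef. So by Lemma 7.2(3) and Bertini's theorem there is a smooth tower $X_J$ of type $A^J$. It is simply connected and has ample canonical bundle.

We have
$$A_1^J\cdot H=1200d,\qquad A_2^J\cdot H=5200d,\qquad A_j^J\cdot H-12\cdot10^{j+1}d\in\{0,4\}\quad(j\ge3).\tag{5}$$
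By the Hodge index theorem,
$$K_{X_J}^2=2^{14}\Big(K_Y+\sum A_j^J\Big)^2\le2^{12}\Big(\big(K_Y+\sum A_j^J\big)\cdot H\Big)^2\le c_0d^2,\tag{6}$$
where $c_0$ is an absolute constant.

### They are all canonically symplectomorphic

Let $p\notin J$. Apply Theorem 2.1 with $E=E_p$ and $B_j=A_j^J-2^{j-1}E_p$. Then $A=A^J$ and $A'=A^{J\cup\{p\}}$.

Since $L\cdot E_p=2$, we have $m_1=m_2=202$, and $2\cdot10^{j+1}\le m_j\le3\cdot10^{j+1}$ for $j\ge3$. This gives hypothesis (1). Lemma 7.2(2) shows that every $B_j-90L$ is nef, and hypotheses (2) and (3) then follow from Lemma 7.2.

So $X_J$ and $X_{J\cup\{p\}}$ are canonically symplectomorphic. Hence all the $X_J$ are.

### They lie in exponentially many components

We check the hypotheses of Proposition 6.1. Condition (a) holds because $H$ is nef and $(2A^J_i-A^J_j)\cdot H<0$ for $i<j$, by (5). Condition (b) follows from Lemma 7.2(3). For (c), if all the $A^J_j$ extend to a first-order deformation, then so does $L$, and hence so does every $D_j$. Lemma 7.1 then applies.

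So the towers of type $A^J$ with at most rational double points form a connected component $\mathfrak M_J$ of $\mathfrak M$.

Fix $J$, and suppose $\mathfrak M_{J'}=\mathfrak M_J$. Then $X_J$ is also a tower of type $A^{J'}$. A sequence of double covers $X_J=Y_{14}\to\dots\to Y_0=Y$ is determined by choosing an involution of each of $Y_{14},\dots,Y_1$ in turn, and then an isomorphism of the last quotient with $Y$. The sequence determines the line bundle $A_1^{J'}$, and hence $J'$.

Each $Y_j$ is a minimal surface of general type with $K^2\le c_0d^2$. Xiao's theorem [X] states that such a surface has at most $42^2K^2$ automorphisms. So at most $(42^2c_0d^2)^{15}$ subsets $J'$ give the component $\mathfrak M_J$. The surfaces $X_J$ therefore represent at least
$$\frac{2^{4d^2}}{(42^2c_0d^2)^{15}}$$
deformation classes.

Given a large $n$, take $d=\lfloor\sqrt{n/c_0}\rfloor$. Then $K_{X_J}^2\le n$ by (6). Since $4\log2>1$, the displayed number exceeds $e^{n/c_0}$ for all sufficiently large $n$. This proves Theorem A, with $\kappa=1/c_0$. ∎

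## References

[AAK] A. Akhmedov, D. Auroux, L. Katzarkov, *Canonical symplectic forms on Horikawa surfaces*, arXiv:2612.00600.

[AK] A. Akhmedov, L. Katzarkov, *Diffeomorphisms between Horikawa surfaces on the Noether line*, arXiv:2612.00580.

[C1] F. Catanese, *Canonical symplectic structures and deformations of algebraic surfaces*, arXiv:math/0608110.

[C2] F. Catanese, *Chow varieties, Hilbert schemes and moduli spaces of surfaces of general type*, J. Algebraic Geom. 1 (1992).

[CLW] F. Catanese, M. Lönne, B. Wajnryb, *Moduli spaces of surfaces and monodromy invariants*, arXiv:1003.3871; see also arXiv:0910.2142.

[CW] F. Catanese, B. Wajnryb, *Diffeomorphism of simply connected algebraic surfaces*, J. Differential Geom. 76 (2007). Section numbers refer to arXiv:math/0405299.

[DL] I. Dolgachev, A. Libgober, *On the fundamental group of the complement to a discriminant variety*, Lecture Notes in Math. 862, Springer, 1981.

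[G] R. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).

[KO] S. Kobayashi, T. Ochiai, *Meromorphic mappings onto compact complex spaces of general type*, Invent. Math. 31 (1975).

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.

[LP] M. Lönne, M. Penegini, *On asymptotic bounds for the number of irreducible components of the moduli space of surfaces of general type*, I and II, arXiv:1402.6438 and arXiv:1507.05779.

[M1] M. Manetti, *Iterated double covers and connected components of moduli spaces*, Topology 36 (1997).

[M2] M. Manetti, *On the moduli space of diffeomorphic algebraic surfaces*, Invent. Math. 143 (2001).

[N] M. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. 16 (1983).

[R] I. Reider, *Vector bundles of rank 2 and linear systems on algebraic surfaces*, Ann. of Math. 127 (1988).

[X] G. Xiao, *Bound of automorphisms of surfaces of general type*, I, Ann. of Math. 139 (1994); II, J. Algebraic Geom. 4 (1995).
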